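\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zar}{\mathrm{Zar}}
\newcommand{\alg}{\mathrm{alg}}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\codim}{codim}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Two-sorted abelian exponentiation is quasiminimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasiminimality, exponential-algebraic closedness, abelian varieties, Ax--Schanuel}

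\begin{document}

\begin{abstract}
We show that two copies of the complex field, linked by the exponential maps of all complex abelian varieties, form a quasiminimal structure. No closedness hypothesis or transcendence conjecture is assumed. In particular, the $\Gamma$-closedness hypothesis in the quasiminimality theorem of Bays and Kirby can be removed for every analytic correspondence between abelian varieties. We also prove that, for arbitrary subvarieties $Z$ of the Lie algebra of an abelian variety $A$ and $W$ of $A$, the set $\exp(Z)$ meets every translate of $W$ if and only if $Z\times W$ is rotund.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Exponential fields and quasiminimality}

A structure is \emph{quasiminimal} if each definable subset of each of its sorts is countable or co-countable. Zilber conjectured that the complex exponential field has this property. Bays and Kirby reduced the conjecture to exponential-algebraic closedness, which says that every free and rotund variety meets the graph of the exponential map \cite[Theorem~1.5]{BK}. More generally, they proved that an analytic $\Gamma$-field is quasiminimal if it is $\Gamma$-closed \cite[Theorem~1.9]{BK}. This covers the exponential maps of simple semiabelian varieties, their case (EXP), and analytic correspondences between such varieties, their case (COR).

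The closedness hypothesis is open in general. For tori it is known for varieties with dominant projection to the Lie algebra \cite{BM}, for those whose projection is a curve \cite{MM}, and for products $L\times W$ with $L$ linear \cite{Gal1}. For abelian varieties, Aslanyan, Kirby and Mantova treated dominant projections \cite{AKM}, and Gallinaro treated products $L\times W$ with $L$ linear and $\exp(L)$ dense \cite{Gal2}.

Unconditional quasiminimality has been proved for several weaker structures. Kirby obtained it for exponentiation blurred by a dense subgroup \cite{Kir19}. Dmitrieva used his method for a correspondence between two elliptic curves, under restrictions on the curves \cite{Dmi}. Gallinaro and Kirby proved it for complex powers \cite{GK}. They work with two sorts, and the domain of the exponential map carries only the structure of a vector space.

\subsection{Two fields linked by abelian exponentiation}

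Here the domain carries its full field structure. For the usual exponential function, such a two-sorted structure was introduced by Zilber \cite{Zil00}. Let $\C^{(2)}_{\mathrm{ab}}$ have two sorts, each a copy of $\langle\C;+,\cdot\rangle$, together with the graph of $\exp_A:LA\to A$ for every complex abelian variety $A$. The Lie algebra $LA\cong\C^{\dim A}$ has its coordinates in the first sort, and $A$ has its projective coordinates in the second.

\begin{theorem}\label{qm}
The structure $\C^{(2)}_{\mathrm{ab}}$ is quasiminimal.
\end{theorem}

Each sort yields a statement about the complex field itself.

\begin{corollary}\label{cor}
The following expansions of $\langle\C;+,\cdot\rangle$ are quasiminimal, where $A$ ranges over all complex abelian varieties.
\begin{enumerate}
\item The expansion by the sets $\exp_A^{-1}(W)$, for all algebraic $W\subseteq A$. These include all relations $P(\wp_1(z_1),\dots,\wp_n(z_n))=0$, with $P$ a polynomial and the $\wp_i$ Weierstrass functions.
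\item The expansion by the sets $\exp_A(Z)$, for all algebraic $Z\subseteq LA$.
\end{enumerate}
In particular, every analytic $\Gamma$-field of type \textup{(COR)} in which both groups are abelian varieties is quasiminimal.
\end{corollary}

The last assertion is the case of (2) in which $Z$ is the graph of a linear map. For these $\Gamma$-fields it is \cite[Theorem~1.9]{BK} with the hypothesis removed.

The analytic part of the proof also settles the existence of exponential points on product varieties. For an abelian subvariety $H\le A$, write $Z/H$ and $W/H$ for the Zariski closures of the images of $Z\subseteq LA$ and $W\subseteq A$ in $L(A/H)$ and $A/H$. The pair $(Z,W)$ is \emph{rotund} if
\begin{equation}\label{rot}
\dim Z/H+\dim W/H\ge\dim A/H\qquad\text{for all }H\le A.
\end{equation}

\begin{theorem}\label{eac}
Let $A$ be a complex abelian variety, and let $Z\subseteq LA$ and $W\subseteq A$ be irreducible closed subvarieties. Then $\exp(Z)$ meets every translate of $W$ if and only if $(Z,W)$ is rotund.
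\end{theorem}

We do not prove Zilber's conjecture, nor its one-sorted analogue for $\wp$. The two sorts are never identified, and the compactness of $A$ is essential to the argument.

\subsection{An overview of the paper}

Section~\ref{background} collects the facts we quote and treats linear $Z$. For non-linear $Z$, the tangent cone at infinity can fail to be rotund with $W$. In section~\ref{cones} we show that rotundity survives if the cone is taken with suitable positive weights along a flag of abelian subvarieties. In section~\ref{points} we solve the equations one step of this flag at a time, starting with the slowest, and prove Theorem~\ref{eac}. Section~\ref{qmsection} deduces Theorem~\ref{qm} by a back-and-forth argument, adapting the predimension strategy of \cite{BK}.

\section{Algebraic background}\label{background}

\subsection{Conventions and quoted results}

Varieties are closed and irreducible unless we say otherwise. A \emph{general} point lies outside a proper Zariski-closed set, and a \emph{very general} point lies outside a countable union of them. An abelian variety has only countably many abelian subvarieties. These, and all homomorphisms between abelian varieties, are defined over any algebraically closed field of definition. We call $(Z,W)$ \emph{transverse} if it is rotund and $\dim Z+\dim W=\dim A$.

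\begin{fact}[Ax--Schanuel \cite{Ax}]\label{ax}
Let $Y\subseteq LA$ be a connected complex submanifold, and let $H\le A$ be minimal such that $\exp Y$ lies in a coset of $H$. Then
\[\dim Y^{\Zar}+\dim(\exp Y)^{\Zar}\ge\dim Y+\dim H.\]
\end{fact}

\begin{fact}[Weak Zilber--Pink {\cite[Theorem~11.4]{BK}}]\label{zp}
For each $W\subseteq A$ there is a finite set $\mathcal H$ of proper abelian subvarieties with the following property. Suppose $N\le A$, $X$ is a component of $W\cap(c+N)$ with $c\in X$, and $\dim X>\dim W-\codim N$. Then for some $N'\in\mathcal H$ we have $X\subseteq c+N'$ and
\[\dim X\le\dim\big(W\cap(c+N')\big)+\dim(N\cap N')-\dim N'.\]
\end{fact}

\subsection{Rotundity and tangent spaces}

Suppose $A=\prod A_j$ and $W=\prod W_j$ with $W_j\subseteq A_j$. A \emph{product subgroup} is a subgroup $\prod H_j$ with $H_j\le A_j$. The link between rotundity and transversality appears in \cite{Kir19,Gal2}. We need a version which uses only product subgroups.

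\begin{lemma}\label{tangent}
For $Z\subseteq LA$ the following are equivalent:
\begin{enumerate}
\item $(Z,W)$ is rotund;
\item the inequality in \eqref{rot} holds for all product subgroups;
\item $T_zZ+T_wW=LA$ for general $z\in Z$ and $w\in W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only (2)$\Rightarrow$(3) needs proof. Let $L=T_zZ$ for a very general $z$, so that $\dim L/H=\dim Z/H$ for all $H$. Take a maximal product subgroup $H$ with $LH\subseteq L+T_wW$ for general $w$. Passing to $A/H$, we may assume $H=0$. By (2) it suffices to show that $L\cap T_wW=0$ for general $w$.

Suppose not. On a suitable open subset of $W$, the map to $LA/L$ given by a branch of the logarithm has constant rank and positive-dimensional connected fibres $Y$. Along such a fibre the space $U=L+T_wW$ is constant, because $U/L$ is the tangent space to the image. The condition $T_wW\subseteq U$ is Zariski-closed on the smooth locus of $W$, so it holds at general points of $Y^{\Zar}$. Since $T_wW=\bigoplus T_{w_j}W_j$, the space $U$ contains the general tangent spaces of the projection of $Y^{\Zar}$ to each $A_j$. These span $LH_j$, where $H_j$ is the abelian subvariety generated by differences of points of that projection. So $U$ contains the Lie algebra of a non-zero product subgroup. By countability, one such subgroup serves for a Zariski-dense set of $w$, and hence for general $w$. This contradicts maximality.
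\end{proof}

\subsection{Linear subspaces}

When $\exp L$ is dense in the complex topology, the next lemma is immediate, as in \cite{Gal2}. We only have Zariski density.

\begin{lemma}\label{linear}
Let $L\subseteq LA$ be a linear subspace with $\exp L$ Zariski-dense in $A$. Let $X\subseteq A$ be a subvariety of dimension $d=\codim L$, and let $X^\circ$ be a dense Zariski-open set of smooth points $x\in X$ with $L\oplus T_xX=LA$. Then $X^\circ+\exp L=A$.
\end{lemma}
\begin{proof}
We may assume $d>0$. Let $T$ be the closure of $\exp L$, a real subtorus with Lie algebra $\mathfrak t$ and real codimension $r$. The set $X^\circ+\exp L$ is open and invariant under $\exp L$, hence under $T$. So it suffices to show that $X^\circ$ meets each coset of $T$. Translating $X$, we need only consider $T$ itself. Suppose $X\cap T\subseteq X':=X\smallsetminus X^\circ$.

Let $\Theta$ be the invariant $(d,d)$-form on $A$ induced by a volume form on $LA/L$. It gives a non-zero positive measure $\mu$ on $X$. If $e^{2\pi im}$ is a non-trivial character of $A/T$, then $dm$ is a non-zero real linear form on $LA/L$. Hence $\Theta=dm\wedge\beta$ with $\beta$ invariant, so $e^{2\pi im}\Theta$ is exact and has integral zero over $X$. Therefore $\mu$ pushes forward to a Haar measure on $A/T$. In particular, the points of $X$ within $\eps$ of $T$ have measure at least $c\eps^r$, for some $c>0$.

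Cover $X$ by finitely many compact subanalytic sets, each carrying a branch of the logarithm, and let $P\subseteq LA/L$ be the union of their images. The multiplicities of these maps are bounded almost everywhere. So for some period $\lambda$, and for arbitrarily small $\eps$, the part of $P$ within $\eps$ of $(\lambda+\mathfrak t)/L$ has volume at least $c'\eps^r$. By Fubini's theorem and the compactness of $P$, the set $P\cap(\lambda+\mathfrak t)/L$ has positive measure in $(\lambda+\mathfrak t)/L$. Its points all come from $X\cap T\subseteq X'$.

Cover $\exp^{-1}(X')$ by countably many complex manifolds, each mapping submersively onto a locally closed complex submanifold of $LA/L$. One of the images meets $(\lambda+\mathfrak t)/L$ in positive measure. It then contains an open piece of that space, and hence of $(\lambda+L')/L$, where $L'=\mathfrak t+i\mathfrak t$. A local section gives a connected manifold $Y\subseteq(\lambda+L')\cap\exp^{-1}(X')$ mapping isomorphically onto an open subset of $(\lambda+L')/L$.

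Take $H$ for this $Y$ as in Fact~\ref{ax}. Then $L'\subseteq L+LH$. So the image of $T$ in $A/H$ has a complex Lie algebra, and is an abelian subvariety. Zariski density now forces $L+LH=LA$. Since $Y$ lies in a coset of $L'\cap LH$, Fact~\ref{ax} gives
\[\dim X'\ge\dim Y+\dim H-\dim(L'\cap LH)=(\dim L'-\dim L)+\codim L'=d,\]
a contradiction.
\end{proof}

\section{Weighted cones at infinity}\label{cones}

\subsection{Weightings}

Fix a decomposition $A=A_1\times\dots\times A_n$ into non-zero factors, with $W=\prod W_j$. Later we only need $n=1$, but the induction produces products.

\begin{defn}
A \emph{weighting} $r$ consists, for each $j$, of a chain of abelian subvarieties $0=H_{j,0}<\dots<H_{j,m_j}=A_j$ and rational weights $r_{j,1}>\dots>r_{j,m_j}$. It is \emph{positive} if all the weights are positive.

Let $A_r$ be the product of the factors $H_{j,i}/H_{j,i-1}$, and let $W_r=\prod W_{j,i}$. Here $W_{j,i}$ is a component of a very general fibre of $W_j/H_{j,i-1}\to W_j/H_{j,i}$, translated into $H_{j,i}/H_{j,i-1}$.
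\end{defn}

For $H_{j,i-1}\le H\le H_{j,i}$ we have
\begin{equation}\label{ranks}
\dim W_{j,i}/H=\dim W_j/H-\dim W_j/H_{j,i}.
\end{equation}
By Lemma~\ref{tangent}, transversality with $W_r$ therefore does not depend on the choice of fibres. For very general $w$, write $\operatorname{gr}T_wW\subseteq LA_r$ for the associated graded space of $T_wW$. By \eqref{ranks}, its image modulo a product subgroup $H$ of $A_r$ has dimension $\dim W_r/H$.

Choose a basis of $LA$ adapted to the chains, and use it to identify $LA$ with $LA_r$. Let $\eps^r$ act on the $(j,i)$ block as multiplication by $\eps^{r_{j,i}}$. For a variety $Z$ over $\C((\eps))$, let $\lim_rZ$ be the specialization at $\eps=0$ of the projective closure of $\eps^rZ$, taken as a cycle. It does not depend on the adapted basis. Its \emph{affine} components are those not contained in the hyperplane at infinity. We say that $r$ is \emph{good for $Z$} if $(Z',W_r)$ is transverse for some affine component $Z'$.

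\begin{theorem}\label{cone}
If $Z\subseteq LA$ is a complex variety and $(Z,W)$ is transverse, then some positive weighting is good for $Z$.
\end{theorem}

The Chow form of $\lim_rZ$ is the initial form, with respect to $r$, of the Chow form of $Z$; see \cite{KSZ}. Two consequences will be used.
\begin{enumerate}
\item[(C1)] For fixed chains, the space of weights is a finite union of relatively open polyhedra on each of which $\lim_rZ$ is constant. They are defined by linear conditions with integer constant terms, and with integer coefficients bounded in terms of $\dim A$ and $\deg Z$.
\item[(C2)] If $r'$ is a weighting of $A_r$, then $r+\tau r'$ is a weighting of $A$ for small rational $\tau>0$, and $\lim_{r+\tau r'}Z=\lim_{r'}\lim_rZ$.
\end{enumerate}

\begin{lemma}\label{compose}
For small $\tau>0$, the weighting $r+\tau r'$ is good for $Z$ if and only if $r'$ is good for some affine component of $\lim_rZ$, with respect to $W_r$. In that case $r$ is good for $Z$.
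\end{lemma}
\begin{proof}
The equivalence follows from (C2) and \eqref{ranks}. For the last assertion it suffices, after renaming, to show that a complex variety $Z$ with a good weighting $r$ is transverse to $W$.

Let $Z'$ be a component witnessing goodness. For a product subgroup $H\le A$, the associated graded group $\operatorname{gr}H$ is a product subgroup of $A_r$, and its Lie algebra is the limit of $\eps^rLH$. A general tangent space of $Z'$ is a limit of spaces $\eps^rT_zZ$, and $\operatorname{gr}T_wW$ is the limit of $\eps^rT_wW$. Ranks cannot increase in a limit, so
\[\dim Z/H+\dim W/H\ge\dim Z'/\operatorname{gr}H+\dim W_r/\operatorname{gr}H\ge\dim A/H.\]
Lemma~\ref{tangent} finishes the proof.
\end{proof}

The next proof uses elementary modifications of lattices, in the manner of Langton \cite{Lan}.

\begin{lemma}\label{start}
Let $z_*\in Z(\C((\eps)))$ be a smooth point whose tangent space $T$ is complementary to $T_wW\otimes\C((\eps))$ for general $w\in W(\C)$. Then some weighting is good for $Z-z_*$.
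\end{lemma}
\begin{proof}
Fix a very general $w$, and let $\pi$ be the quotient map by $T_wW\otimes\C((\eps))$. An integer weighting $r$ gives a lattice $B=\eps^{-r}(LA\otimes\C[[\eps]])$ with $B/\eps B=LA_r$. Choose $r$ to minimize the finite length of $\pi(B)/\pi(T\cap B)$. Let $L\subseteq LA_r$ be the reduction of $T\cap B$.

Let $H$ be a product subgroup of $A_r$, and let $B'\supseteq B$ be the lattice with $\eps B'/\eps B=LH$. It comes from the integer weighting obtained by raising the weights on $H$ by one and merging equal weights. The module $(T\cap B')/(T\cap B)$ has length $\dim(L\cap LH)$. The module $\pi(B')/\pi(B)$ has length $\dim H-\dim(LH\cap\operatorname{gr}T_wW)$. So replacing $B$ by $B'$ changes the minimized length by
\[\dim L/H+\dim W_r/H-\dim A_r/H.\]
This is non-negative by the choice of $r$. Hence $(L,W_r)$ is transverse.

Now subtract a large integer from all the weights. Since $z_*$ is a smooth point, $L$ becomes an affine component of the limit of $Z-z_*$.
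\end{proof}

\subsection{Existence of a positive weighting}

\begin{proof}[Proof of Theorem~\ref{cone}]
Let $G=(\C^\times)^n\ltimes LA$, acting on $LA$ by translations and by a scalar on each $LA_j$. Let $S$ be the stabilizer of $Z$ in $G$. We use lexicographic induction on
\[(\dim A,\ -n,\ \deg Z,\ -\dim S).\]
This is well-founded, since $n\le\dim A$ and $\dim S\le2\dim A$. The case $A=0$ is trivial.

Translating $Z$ by a complex vector does not change its limit under a positive weighting. So we may assume that $S^\circ=S_0\ltimes L$, where $S_0\subseteq(\C^\times)^n$ is a torus and $L\subseteq LA$ is a linear subspace. Group the factors of $A$ according to the character $\nu$ by which $S_0$ acts. This gives $A=\prod A_\nu$, $W=\prod W_\nu$ and $L=\bigoplus L_\nu$.

\medskip
\emph{Case 1: for some $\nu$ we have $L_\nu+T_wW_\nu=LA_\nu$ for general $w$.}
Then $\dim L_\nu\ge\codim W_\nu$. On the other hand, rotundity gives
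\[\dim Z-\codim W_\nu\le\dim Z/A_\nu\le\dim Z-\dim L_\nu.\]
So equality holds throughout. Thus $(Z/A_\nu,W/A_\nu)$ is transverse, and $Z/L_\nu\to Z/A_\nu$ is generically finite.

By induction, $Z/A_\nu$ has a positive good weighting, witnessed by a component $Z''$ of the limit. Over the Puiseux field, $Z''$ defines a valuation on the function field of $Z/A_\nu$. Extend it to the function field of $Z/L_\nu$. Give $A_\nu$ a single positive weight exceeding the pole orders of the coordinates on $LA_\nu/L_\nu$. Then $L_\nu\times Z''$ is a component of the limit of $Z$, and it is transverse to the corresponding $W_r$.

\medskip
\emph{Case 2: the characters $\nu$ lie in an open half-space.}
Then $Z$ is invariant under a cocharacter of $S_0$ which is positive on every factor. That cocharacter is a positive good weighting.

\medskip
\emph{Case 3: neither of the above holds.}
Fix a general $w$. For each $\nu$ choose a non-zero linear form $\zeta_\nu$ on $LA_\nu$ vanishing on $L_\nu+T_wW_\nu$. The map $Z\to LA/T_wW$ is dominant, so the $\zeta_\nu$ are algebraically independent on $Z$. There is a relation $\sum a_\nu\nu=0$ with non-negative integers $a_\nu$, not all zero. The polynomial $f=\prod\zeta_\nu^{a_\nu}$ is $S^\circ$-invariant and is not constant on $Z$.

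Take a curve in $Z$ through a general point, on which $f$ is not constant, and take a branch of it at a pole of $f$. This gives a point $z_*$ as in Lemma~\ref{start} such that $f(z_*)$ has a pole. We claim that there are good weightings for $Z-z_*$ whose least weight is arbitrarily large. The claim proves the theorem: once the least weight is positive and exceeds the pole order of $z_*$, we have $\lim_r(Z-z_*)=\lim_rZ$.

Suppose the least weights are bounded above. Consider a polyhedron from (C1) which consists of good weights. The least weight attains its maximum on the closure at a rational point. After merging equal weights, that point is good, by Lemma~\ref{compose}. The maximum lies in $\frac1N\Z$, where $N$ depends only on $\dim A$ and $\deg Z$, and not on the chains. Good weightings exist by Lemma~\ref{start}. So there is a good weighting $r$ whose least weight is as large as possible. Let $Z'$ be a component witnessing that it is good.

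We check that $(Z',W_r)$ precedes $(Z,W)$ in the induction. This is clear if $A_r$ has more than $n$ factors. Otherwise $A_r=A$ and $W_r=W$, and we are done if $\deg Z'<\deg Z$. In the remaining case $Z'$ is the whole limit cycle. It is then the specialization of $gZ$, where $g:x\mapsto\eps^r(x-z_*)$ is a point of $G$ over some $\C((\eps^{1/q}))$. So $Z'$ lies in the closure of the $G$-orbit of $Z$ in the Chow variety.

Suppose $Z'$ lies in the orbit itself. The orbit map is smooth, so Hensel's lemma gives $h\in G(\C[[\eps^{1/q}]])$ with $gZ=hZ$. Multiplying $h$ by an element of $S(\C)$, we may assume that $h^{-1}g$ lies in $S^\circ$. Then $f(z_*)=f(h^{-1}gz_*)=f(h^{-1}(0))$ has no pole, a contradiction. So $Z'$ lies in the boundary of the orbit, and its stabilizer has larger dimension.

By induction there is a positive weighting $r'$ which is good for $Z'$. By Lemma~\ref{compose}, $r+\tau r'$ is good for $Z-z_*$ for small $\tau>0$. Its least weight is larger than that of $r$, a contradiction.
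\end{proof}

\section{Exponential points}\label{points}

\subsection{Branches and regularity}

Let $(Z,W)$ be transverse, with $A$ and $W$ defined over a countable algebraically closed field $K_1\subseteq\C$. The variety $Z$ need not be defined over $K_1$. For $H\le A$ put
\[\kappa(H)=\dim Z+\dim W/H-\dim A/H.\]

\begin{defn}
An \emph{$H$-branch} is a connected complex submanifold $Y\subseteq Z$ of dimension $\kappa(H)$ with $\exp Y\subseteq W+H$. It is \emph{dense} if its image in $W/H$ lies in no proper $K_1$-subvariety.

Suppose we are given, for each $H$, proper Zariski-closed subsets $Z_H\subset Z$ and $W_H\subset W/H$, with $W_H$ defined over $K_1$. The pair $(Z,W)$ is \emph{regular} with these exceptional sets if an $H$-branch $Y$ disjoint from $Z_H$ is dense whenever one of the following holds:
\begin{enumerate}
\item[(R1)] the image of $Y$ in $W/H$ is not contained in $W_H$;
\item[(R2)] $Y$ is a dense $H^+$-branch for some $H^+\ge H$ with $W+H^+=W+H$.
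\end{enumerate}
\end{defn}

A non-empty connected open subset of a dense branch is dense. A dense $0$-branch is a point $z\in Z$ with $\exp z$ generic in $W$ over $K_1$.

\begin{prop}\label{solve}
Fix sets $Z_H$ and $W_H$ as above. Let $\mathcal A$ be the set of $\alpha\in LA$ for which $(Z+\alpha,W)$ is regular with exceptional sets $Z_H+\alpha$ and $W_H$. There is a constant $C$ such that, for every $\alpha\in\mathcal A$, some $z\in Z$ with $\|z\|\le C$ has $\exp(z+\alpha)$ generic in $W$ over $K_1$.
\end{prop}

\subsection{Infinitesimal preliminaries}

We work in a non-principal ultrapower, to which all the preceding notions transfer. In this section, \emph{definable} means definable with parameters in ${}^*\R_{\mathrm{an}}$, and $o(1)$ denotes a uniformly infinitesimal quantity. We use the following standard facts.
\begin{enumerate}
\item[(S1)] The standard part of a bounded definable set is a closed subanalytic set of no larger dimension \cite{vdD}.
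\item[(S2)] A definable map from a polydisc to a standard projective variety is constant up to infinitesimals on the monad of each standard point outside a nowhere dense set.
\item[(S3)] Suppose a definable complex analytic set of pure dimension $\kappa$ has as its standard part, locally, a complex manifold $Y_0$ of dimension $\kappa$. Then near each point of $Y_0$ outside a nowhere dense set, it contains a definable holomorphic graph infinitesimally close to $Y_0$.
\item[(S4)] Suppose analytic sets of a fixed pure dimension converge locally, in the Hausdorff sense, to an analytic set of that dimension which meets a submanifold $M$ properly. Then their intersections with $M$ are eventually proper on compact sets, and converge to the intersection of the limit with $M$ \cite{TW}.
\end{enumerate}
For (S2), apply (S1) to the graph and to the set of discontinuities. Over a point outside a nowhere dense set, the standard part of the graph has a finite fibre and the map is continuous on the monad. A segment in the monad then has connected, hence constant, standard image. For (S3), project to a tangent space of $Y_0$. Locally this is a finite branched cover, and it is trivial over any standard polydisc missing the standard part of the branch locus.

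\subsection{Solving along a flag}

\begin{proof}[Proof of Proposition~\ref{solve}]
Let $r_1>\dots>r_m>0$ be the weights given by Theorem~\ref{cone} with $n=1$. Let $R$ be infinite, and let $\alpha\in{}^*\!\mathcal A$. By transfer, it is enough to find a dense $0$-branch $z+\alpha$ with $\|z\|\le R^{r_1+1}$.

\medskip
\emph{Windows.} Let $H\le A$ be standard, and put $\kappa=\kappa(H)$. A \emph{window for $H$} consists of the following data.
\begin{itemize}
\item A standard chain $0=H_0<\dots<H_m=H$, with a linear splitting $LA=V_1\oplus\dots\oplus V_m\oplus V_\infty$ such that $LH_i=V_1\oplus\dots\oplus V_i$. The length $m$ depends on the window.
\item For each $i$, the tangent space $T_i\subseteq V_i$ to the fibre of $W/H_{i-1}\to W/H_i$ at a very general point.
\item Positive numbers $\rho_1,\dots,\rho_m$, with $\rho_m$ and each $\rho_i/\rho_{i+1}$ infinite.
\item A definable holomorphic embedding $z$ of the unit polydisc in ${}^*\C^\kappa$ into ${}^*Z$. It misses all the sets $Z_{H'}$, it satisfies $\|z\|\le R^{r_1+1}$, and $z+\alpha$ parametrizes a dense $H$-branch.
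\end{itemize}
We require the components of $z$ to satisfy
\begin{equation}\label{window}
z_i(s)-z_i(0)=\rho_i\big(\ell_i(s)+o(1)\big),\qquad z_\infty(s)-z_\infty(0)=o(1),
\end{equation}
where the $\ell_i$ are standard linear maps which together induce an isomorphism $\C^\kappa\to\bigoplus V_i/T_i$.

To \emph{shrink} at a standard point $s_0$ is to substitute $s_0+\tau s$ for $s$, where $\tau$ is infinitesimal and $\tau\rho_m$ is infinite. By the Cauchy estimates, shrinking takes windows to windows. It also produces \eqref{window} from weaker data, in which the $\ell_i$ are standard holomorphic maps and $z_\infty$ has finite variation. The new linear maps are then the derivatives at $s_0$.

There is a window for $A$. To see this, rescale ${}^*Z$ by the factors $R^{-r_i}$. Its standard part has a component $Z'$ transverse to $W_r$. Choose a general point of $Z'$ outside the standard parts of the countably many rescaled sets $Z_{H'}$, all of which have smaller dimension. Apply (S3) there, and shrink. Every $A$-branch is dense, since $W/A$ is a point.

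A window for $0$ is the point we want. So it suffices to pass from a window for $H\ne0$ to a window for a smaller subgroup. Put $H'=H_{m-1}$. Let $H''/H'$ be the Zariski closure of $\exp\ell_m(\C^\kappa)$ in $H/H'$.

\medskip
\emph{First suppose $H''\ne H$.} Since $\ell_m(\C^\kappa)+T_m=V_m$, the space $T_m$ surjects onto $L(H/H'')$. So $W+H''=W+H$ and $\kappa(H'')=\kappa$. By (R2), our branch is a dense $H''$-branch.

Modulo $LH''$, the variation of $z_m$ is at most $\theta\rho_m$ for some positive infinitesimal $\theta$. Shrink at $0$ with $\tau\rho_m=\min(\theta^{-1/2},\rho_m^{1/2})$, which makes this variation infinitesimal. Replace $V_m$ and $T_m$ by their intersections with $LH''$, and move a complement into $V_\infty$. If $H''=H'$, delete the last step of the chain. The result is a window for $H''$.

\medskip
\emph{Now suppose $H''=H$.} Put $d=\dim T_m$. Over a smooth dense $K_1$-open set $U\subseteq W/H$, the fibres of $W/H'\to W/H$ form an algebraic family of $d$-cycles. After reducing $U$, the intersections of $W_{H'}$ with these fibres lie in an algebraic family of $(d-1)$-cycles, which is empty if $d=0$.

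The branch is dense, so the parameters $s$ with image outside $U$ form a definable set of lower dimension. By (S1) and (S2) we may shrink so that every parameter has its image in $U$, and so that the Chow points of both cycles are constant up to infinitesimals. Let $X_1$ and $X_2$ be their standard parts, of dimensions $d$ and $d-1$. They lie in $c+H/H'$, where $c$ is the standard part of $\exp(z(0)+\alpha)$ in $A/H'$.

The subspace
\[\Lambda=\ell_m\big(\{s:\ell_i(s)\in T_i\text{ for all }i<m\}\big)\]
is a complement to $T_m$ in $V_m$. Consider the invariant $(d,d)$-form on cosets of $H/H'$ induced by a volume form on $V_m/\Lambda$. Its integral over a cycle depends only on the homology class. The integral is positive on the fibre with tangent space $T_m$, so it is positive on $X_1$. Hence some component $X$ of $X_1$ has tangent spaces complementary to $\Lambda$ on a dense Zariski-open set $X^\circ$. We may take $X^\circ$ to be smooth, and disjoint from $X_2$ and from the other components of $X_1$.

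We now apply Lemma~\ref{linear} in $H/H'$, with $L=\ell_m(\C^\kappa)$. Since $L\supseteq\Lambda$, we can first cut $X$ down to a subvariety of dimension $\codim L$ which meets $X^\circ$ and is generically transversal to $L$. We obtain a standard $s_1\in\C^\kappa$ with $c+\exp\ell_m(s_1)\in X^\circ$. In a small standard ball about $s_1$, put
\begin{align*}
Y_0&=\{s:c+\exp\ell_m(s)\in X^\circ\},\\
\mathcal Y&=\{s:\exp(z(s/\rho_m)+\alpha)\in W+H'\}.
\end{align*}
Then $Y_0$ is a manifold of dimension $\kappa-(\dim V_m-d)=\kappa(H')$. The set $\mathcal Y$ is definable, since $z(s/\rho_m)$ has finite variation modulo $LH'$.

By \eqref{window} and the Cauchy estimates, the point $p(s)=\exp(z(s/\rho_m)+\alpha)\bmod H'$ is infinitesimally close to $c+\exp\ell_m(s)$. Consider the set of pairs $(s,u)$ with $u\in H/H'$ and $p(s)+u\in W/H'$. It is analytic of pure dimension $\kappa+d$. Its standard part is given by $c+\exp\ell_m(s)+u\in X_1$, and this meets $u=0$ properly, in $Y_0$. By (S4), $\mathcal Y$ has pure dimension $\kappa(H')$ and standard part $Y_0$.

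By (S3), $\mathcal Y$ contains a holomorphic graph $\varphi$ close to a piece of $Y_0$. Then $z(\varphi/\rho_m)+\alpha$ parametrizes an $H'$-branch. Its image misses $W_{H'}$, because $X^\circ$ misses $X_2$. So it is dense, by (R1).

For $i<m$, the $i$-th component of this map has the form \eqref{window} with radius $\rho_i/\rho_m$, and with $\ell_i$ replaced by its restriction to $Y_0$. The other components have finite variation. Suppose a tangent vector $s$ to $Y_0$ has $\ell_i(s)\in T_i$ for all $i<m$. Then $\ell_m(s)$ lies both in $\Lambda$ and in a tangent space of $X^\circ$, so $\ell_m(s)=0$, and therefore $s=0$. Comparing dimensions, the tangent spaces of $Y_0$ map isomorphically to $\bigoplus_{i<m}V_i/T_i$. Shrinking gives a window for $H'$. If $m=1$, then $\kappa(H')=0$ and no shrinking is needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eac}]
If \eqref{rot} fails for $H$, then the image of $W-\exp Z$ in $A/H$ has measure zero. So $\exp Z$ misses some translate of $W$.

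Conversely, rotundity is invariant under translation, so it suffices to show that $\exp Z$ meets $W$. Using Lemma~\ref{tangent}, replace $Z$ by a subvariety so that $(Z,W)$ is transverse. Choose a field $K_1$ as above.

Let $W'\subset W/H$ be a proper $K_1$-subvariety. Stratify the map $Z\times W'\to A/H$ given by $(z,w)\mapsto w-\exp z$, and apply Sard's theorem. Almost every fibre is empty or has dimension less than $\kappa(H)$. There are countably many pairs $(H,W')$. So for almost every $\alpha$, all branches of $(Z+\alpha,W)$ are dense, and the pair is regular with empty exceptional sets.

Take such $\alpha_n\to0$. Proposition~\ref{solve} gives a bounded sequence $z_n\in Z$ with $\exp(z_n+\alpha_n)\in W$. Any limit point $z$ lies in $Z$ and has $\exp z\in W$.
\end{proof}

\section{Quasiminimality}\label{qmsection}

\subsection{Predimension}

Call a countable algebraically closed field $K\subseteq\C$ \emph{closed} if the following holds. For all $A$, $Z$ and $W$ defined over $K$, each isolated point $x$ of $Z\cap\exp^{-1}W$ has both $x$ and $\exp x$ rational over $K$. Isolated points are countable in number, so every countable set lies in a closed field. In a closed field, $x$ is $K$-rational if and only if $\exp x$ is.

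Fix a closed field $K$. A \emph{tuple} is a point $x\in LA$, for some abelian variety $A$ over $K$. Let $N(x)\le A$ be minimal such that $x\in LN(x)+LA(K)$. The tuple is \emph{free} if $N(x)=A$. Put
\[\delta(x)=\delta_K(x)=\trd(x/K)+\trd(\exp x/K)-\dim N(x).\]
The two transcendence degrees are computed separately, one in each sort.

\begin{lemma}\label{dim}
Let $Z$ and $W$ be the loci of $x$ and $\exp x$ over $K$. Every component of $Z\cap\exp^{-1}W$ through $x$ has dimension $\delta(x)$. In particular $\delta(x)\ge0$, with equality only if $x$ is $K$-rational.
\end{lemma}
\begin{proof}
Translating by a $K$-point, we may assume that $x$ is free. A component $X$ through $x$ has dimension at least $\dim Z+\dim W-\dim A=\delta(x)$. Cutting $X$ by affine subspaces over $K$ produces isolated points, so the $K$-points are dense in $X$. Hence the Zariski closures of $X$ and $\exp X$ are defined over $K$, and they equal $Z$ and $W$. The smallest coset containing $\exp X$ is also defined over $K$, so it is $A$. Fact~\ref{ax} now gives $\dim X\le\delta(x)$.
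\end{proof}

A tuple $a$ is \emph{strong} if $\delta(a,b)\ge\delta(a)$ for every tuple $b$.

\begin{lemma}\label{over}
Suppose $a$ is strong, and $K'\supseteq K$ is a closed field over which $a$ is rational. Then $\delta(a,b)\ge\delta(a)+\delta_{K'}(b)$ for every tuple $b$.
\end{lemma}
\begin{proof}
Let $H$ be minimal such that $\bar b=b\bmod LH$ is $K'$-rational. Then $\exp\bar b$ is $K'$-rational too. In passing from $(a,\bar b)$ to $(a,b)$, the two transcendence degrees increase by at least $\trd(b/K')$ and $\trd(\exp b/K')$. The dimension of $N$ increases by at most $\dim H$. So $\delta(a,b)\ge\delta(a,\bar b)+\delta_{K'}(b)$, and $\delta(a,\bar b)\ge\delta(a)$.
\end{proof}

\subsection{Realizing extensions}

The use of Fact~\ref{zp} in the next proof is adapted from \cite[Proposition~11.5]{BK}.

\begin{prop}\label{realize}
Let $a,a'\in LB$ be free and strong. Suppose that $a$ and $a'$ have the same locus over $K$, and that the same holds for $\exp a$ and $\exp a'$. Let $b\in LC$ be such that $(a,b)$ is free and $\delta(a,b)=\delta(a)$. Then there is $b'\in LC$ such that $(a',b')$ and $\exp(a',b')$ have the same loci over $K$ as $(a,b)$ and $\exp(a,b)$.
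\end{prop}
\begin{proof}
Let $Z$ and $W$ be the loci of $(a,b)$ and $\exp(a,b)$. Let $Z_1\subseteq LC$ and $W_1\subseteq C$ be components of their fibres over $a'$ and $\exp a'$. Put $K_1=K(\exp a')^{\alg}$. For $H\le C$ we have
\[e_H:=\dim Z_1/H+\dim W_1/H-\dim C/H=\delta(a,b\bmod LH)-\delta(a)\ge0,\]
and $e_0=0$. So $(Z_1,W_1)$ is transverse. We show that it is regular.

Fix $H\le C$. Put $D=B\times C/H$, and let $\bar Z$ and $\bar W$ be the closures of the images of $Z$ and $W$ in $LD$ and $D$. Let $\mathcal H$ be the finite set given by Fact~\ref{zp} for $\bar W$. For $N'\in\mathcal H$, consider the points lying in fibres of $\bar Z\to\bar Z/N'$, or of $\bar W\to\bar W/N'$, whose dimension exceeds that of the generic fibre. These points lie in proper $K$-closed subsets of $\bar Z$ and $\bar W$. Take the fibres of those subsets over $a'$ and $\exp a'$. This gives proper closed subsets $Z_H\subset Z_1$ and $W_H\subset W_1/H$, the latter defined over $K_1$. Enlarge $Z_H$ to contain the fibres of $Z_1\to Z_1/H$ of excess dimension.

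Let $Y$ be an $H$-branch disjoint from $Z_H$. The map $Y\to L(C/H)$ has generic rank at least $\kappa(H)-\dim Z_1+\dim Z_1/H=e_H$. Take a closed field $K'\supseteq K$ over which $a'$ is rational. Choose $y\in Y$ at which this map has its generic rank. We also require $y$ to lie outside the countably many proper analytic subsets of $Y$ cut out by $K'$-polynomial conditions on $\bar y=y\bmod LH$, or on $\exp\bar y$. The loci of $\bar y$ and $\exp\bar y$ over $K'$ then contain the images of $Y$. So Lemma~\ref{dim} gives $\delta_{K'}(\bar y)\ge e_H$.

Put $x=(a',\bar y)$ and $N=N(x)$. By Lemma~\ref{over},
\[\delta(x)\ge\delta(a')+e_H=\dim\bar Z+\dim\bar W-\dim D.\]
Setting $p=\dim\bar Z-\trd(x/K)$ and $q=\dim\bar W-\trd(\exp x/K)$, this reads
\begin{equation}\label{pq}
p+q\le\codim N.
\end{equation}
If $N=D$, then $q=0$ and $Y$ is dense. So suppose $N\ne D$. The generic point of $\bar Z$ is free, so $p\ge1$, and therefore $q<\codim N$. We show that both (R1) and (R2) fail.

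Suppose (R2) holds. The image of $\exp x$ in $B\times C/H^+$ is then generic in the image of $W$, which lies in no proper coset. Hence $N+H^+/H=D$. Also $\bar W$ is invariant under $H^+/H$. So the fibres of $\bar W\to D/N$ are translates of one another, of dimension $\dim\bar W-\codim N$. The locus of $\exp x$ lies in one of them. This gives $q\ge\codim N$, a contradiction.

For (R1), let $X$ be a component of $\bar W\cap(\exp x+N)$ containing $\exp x$ and its locus. It is defined over $K$, and $\dim X\ge\dim\bar W-q>\dim\bar W-\codim N$. Apply Fact~\ref{zp}, with $c\in X(K)$, to get $N'\in\mathcal H$. The minimality of $N$ gives $N\le N'$. Let $p'$ and $q'$ be the codimensions of $\bar Z\cap(x+LN')$ in $\bar Z$ and of $\bar W\cap(\exp x+N')$ in $\bar W$. Then $p'\le p$, and Fact~\ref{zp} gives $q'\le q-\dim N'+\dim N$. By \eqref{pq},
\[p'+q'\le\codim N'<\dim\bar Z/N'+\dim\bar W/N'.\]
The strict inequality is Lemma~\ref{dim}, applied to the image of $(a,b)$ in $L(D/N')$. So $x$ or $\exp x$ lies in a fibre of excess dimension. Since $y\notin Z_H$, it must be $\exp x$, and so $\exp\bar y\in W_H$. By the choice of $y$, all of $Y$ maps into $W_H$. Thus (R1) fails, and $(Z_1,W_1)$ is regular.

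Proposition~\ref{solve}, with $\alpha=0$, gives $b'\in Z_1$ with $\exp b'$ generic in $W_1$ over $K_1$. Then $\exp(a',b')$ is generic in $W$ over $K$, so $(a',b')$ is free. Since $a'$ is strong, $\delta(a',b')\ge\delta(a')=\delta(a,b)$. This forces $(a',b')$ to be generic in $Z$.
\end{proof}

We also need the standard geometric form of Kummer theory, which plays the role of the good bases of \cite{BK}.

\begin{lemma}\label{kummer}
Suppose $W\subseteq A$ lies in no proper coset. There is $m\ge1$ such that, for each component $W'$ of $[m]^{-1}W$, the set $[n]^{-1}W'$ is irreducible for all $n\ge1$.
\end{lemma}
\begin{proof}
The Albanese variety of a resolution of $W$ surjects onto $A$. So the image of $\pi_1(W^{\mathrm{reg}})$ in $\pi_1(A)$ has finite index, and contains $m\pi_1(A)$ for some $m$. The fundamental group of the part of $W'$ above $W^{\mathrm{reg}}$ then surjects onto $\pi_1(A)$. Hence the preimage of that part under each $[n]$ is smooth and connected.
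\end{proof}

\subsection{The back-and-forth system}

\begin{proof}[Proof of Theorem~\ref{qm}]
Fix a formula in one free variable. Choose a closed field $K$ containing its parameters, over which its abelian varieties and the coordinates on their Lie algebras are defined. We work in the language of the abelian varieties over $K$, with constants for $K$ in both sorts.

For a tuple $a$, let $F(a)$ be the substructure whose first sort is $K(a)$ and whose second sort is $K(\exp(a/m):m\ge1)$. Write $a\sim a'$ if $a$ and $a'$ are free and strong tuples in the same Lie algebra, $a$ and $a'$ have the same locus over $K$, and so do $\exp(a/m)$ and $\exp(a'/m)$ for every $m$. We then have a field isomorphism in each sort from $F(a)$ to $F(a')$.

This map preserves exponentiation. Indeed, suppose $x$ and $\exp x$ are rational over the first and second sorts of $F(a)$. Since $a$ is strong, $\dim N(a,x)=\dim N(a)$. So $x=d\phi(a/m)+k$ for some homomorphism $\phi$, some $m\ge1$ and some $K$-point $k$. Hence $\exp x=\phi(\exp(a/m))+\exp k$, and both equations are preserved. The same applies to the inverse map.

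Let $a\sim a'$ in $LB$, and let $c$ be an element of either sort. We extend the map to $c$. Fix an elliptic curve $E$ over $K$, and choose $x\in LE$ with $c=x$ or $c=\wp_E(x)$, according to the sort of $c$.

Suppose first that $\delta(a,x,b_0)=\delta(a)$ for some tuple $b_0$. By Poincar\'e reducibility, $N(a,x,b_0)$ is isogenous to a product $B\times C$, compatibly with the projection to $B$. So there is a free tuple $(a,b)$ with $F(a,b)=F(a,x,b_0)$ and $\delta(a,b)=\delta(a)$. Dividing $a$, $b$ and $a'$ by an integer changes neither the substructures nor the map between them. So by Lemma~\ref{kummer} we may assume that the locus $W$ of $\exp(a,b)$ has $[n]^{-1}W$ irreducible for all $n$.

Take $b'$ from Proposition~\ref{realize}. Both $\exp((a,b)/n)$ and $\exp((a',b')/n)$ are generic in $[n]^{-1}W$. Both extended tuples are strong, since they have the same predimension as the strong tuples they extend. So $(a,b)\sim(a',b')$.

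Otherwise $\delta(a,x,b_0)\ge\delta(a)+1$ for every $b_0$. Then $(a,x)$ is free and strong, and $x$ and $\exp x$ each add one to the corresponding transcendence degree. Take a closed field $K'\supseteq K$ over which $a'$ is rational, and choose $x'\in LE\smallsetminus LE(K')$. By Lemmas~\ref{dim} and~\ref{over}, $\delta(a',x',b_0)\ge\delta(a')+1$ for every $b_0$. So $(a',x')$ has the same properties. All the relevant loci are products with $LE$ or $E$, and hence $(a,x)\sim(a',x')$.

By symmetry, these maps form a back-and-forth system, so they are elementary. By Lemma~\ref{dim} and the last paragraph, applied to the empty tuple, any two points $x,x'\in LE\smallsetminus LE(K)$ satisfy $x\sim x'$. Thus in each sort, all elements outside $K$ have the same type over $K$. Our formula therefore defines a subset of $K$ or the complement of one.
\end{proof}

Corollary~\ref{cor} follows, because the sets in (1) and (2) are definable in the first and second sorts respectively.

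\begin{remark}
The conclusion of Theorem~\ref{eac} cannot be strengthened to Zariski density without further hypotheses. Let $E=\C/\Z[i]$, $Z=\{z_2=z_1^2\}$ and $W=\{0\}\times E$. This pair is transverse, but $\exp(Z)\cap W$ is a single point. In Proposition~\ref{realize}, such coincidences are excluded by the positivity of $\delta$ over $K$.
\end{remark}

\begin{remark}
Two problems remain beyond this argument. If the sorts are identified, the equations on $LA$ may involve values of $\exp$, and a pole can then destroy a window after some of the equations have been solved. If $A$ is replaced by a torus, the fibres in section~\ref{points} may escape to infinity, so their homology classes no longer give the component $X$.
\end{remark}

\end{document}
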